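# Breaking the doubly exponential bound in Brauer's theorem on p-adic forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $r$ forms of degree at most $d$ over $\mathbb Q_p$ have a common nontrivial zero once the number of variables exceeds $(2r)^{d^{O(\log d)}}$, uniformly in $p$. The best previous general bound, due to Wooley (1998), has exponent $2^{d-1}$.

## 1. Introduction

Let $v_{d,r}$ be the least integer such that, for every prime $p$, any $r$ forms over $\mathbb Q_p$ of positive degree at most $d$ in more than $v_{d,r}$ variables have a common nontrivial zero. Put $v_d=v_{d,1}$.

Artin conjectured that $v_d=d^2$. Ax and Kochen [2] proved the corresponding statement for $p$ large in terms of $d$. However, by Arkhipov–Karatsuba [1] and Lewis–Montgomery [17], for each $\varepsilon>0$ one has $v_d>\exp(d^{1-\varepsilon})$ for infinitely many $d$.

Brauer [6] proved that $v_{d,r}$ is finite. Following Leep and Schmidt [16], Wooley [22] showed that $r$ forms of degree $d$ in more than
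$$(rd^2)^{2^{d-1}}$$
variables have a nontrivial zero. In particular $v_d\le d^{2^d}$, a bound that Heath-Brown [10] calls "still disappointingly large". Better results are known in small degrees [10, 24], and there are Zariski density versions [4, 14]. For general $d$, Wooley's bound is the best known to me. We show that its doubly exponential growth is far from the truth.

**Theorem 1.** *Let $B=\max(4,\lceil\log_2 d\rceil)$. Then*
$$v_{d,r}\le (2r)^{2^{21B^2}}.$$

Thus $\log\log v_d=O((\log d)^2)$. The previous bound was $O(d)$, and the counterexamples give $\log\log v_d\ge(1-\varepsilon)\log d$ infinitely often. The theorem improves on [22] for every $r$ once $d\ge4096$. The constant is not optimised, and I do not know whether $v_d\le\exp(d^{O(1)})$.

**Corollary 2.** *Let $V$ be a smooth, geometrically integral projective variety of degree $d$ over $\mathbb Q$, with $\dim V\ge 2^{2^{22B^2}}$. If $V$ has a real point, then it has a rational point.*

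Previously this required $\dim V\ge d^{2^d}$ [23, §4].

**Method.** We use polar forms, as in Wooley's paper on solvable points [23]. There one passes to a complete intersection and then solves its equations in groups, paying at each step with polar forms of lower degree. In [23] each step lowers the degree by one and squares the number of equations.

We work with an integral model, chosen to minimise a cost in which forms of lower degree are cheap. Minimality prevents any equation from being a short sum of products modulo polars of the lower equations. One factor of each product has at most *half* the degree, so only $\log_2 d$ steps are needed.

The models extend the $p$-adic minimisation of Birch and Lewis [5] by nonlinear moves resembling Néron's dilatations. Regularisation by sums of products is due to Schmidt [21], and a relative version to Lampert and Ziegler [15]. Extracting such sums from a Taylor expansion is an idea from [8, 13].

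## 2. Minimal models

Increasing $d$, assume $d=2^B\ge16$. Let the forms be $f_1,\dots,f_r\in\mathbb Z_p[x_1,\dots,x_n]$. Write $\operatorname{ord}$ for the $p$-adic valuation, and put $\delta=\operatorname{ord}(d!)\le d$.

Fix an integer $Q\ge(2r)^d$, to be chosen in §7. For $0\le b\le B$ put
$$K_b=Q^{d^{8(B-b)}},\qquad m_b=K_b^{d^3},\qquad M_b=K_b^{3d}.$$
Thus $m_b\le K_b^{d^8}=K_{b-1}\le M_{b-1}$ for $b\ge1$.

*Block $b$* is the set of integers $j$ with $2^{b-1}<j\le2^b$. Define *prices* by $c_{d+1}=1$ and $c_j=c_{j+1}/K_b$ for $j$ in block $b$. Then
$$c_j\ge K_b^{-d}\quad(j>2^{b-1}),\qquad c_j\le \frac{c_{j+1}}{K_{b-1}}\le\frac1{K_{b-1}}\quad(j\le2^{b-1}).\tag{1}$$

Fix $k\ge1$. Consider a graded ring $P=\mathbb Z_p[x_1,\dots,x_n,y_1,\dots,y_s]$, in which each $x_i$ has weight $1$ and each $y_i$ has weight in $[1,d]$. Write $|g|$ for the weight of a homogeneous element, and $s_j$ for the number of $y_i$ of weight $j$.

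Suppose that for each $j$ we are given $s_j$ homogeneous elements of weight $j$, called *relations*. Let $A_j$ be the square matrix of coefficients with which the $y_i$ of weight $j$ occur in them. If every $\det A_j\ne0$, we can solve successively for the $y_i$. This gives a unique graded homomorphism $\pi:P\to\mathbb Q_p[x]$ that fixes $x$ and kills the relations.

These data form a *model* if, in addition, $p^{-k}f_i\in\pi(P)$ for all $i$. In that case
$$\text{every zero }(x,y)\in\mathbb Z_p^{n+s}\text{ of the relations satisfies }f_i(x)\equiv0\pmod{p^k}.\tag{2}$$
The *cost* of a model is $\sum_jc_j\operatorname{ord}\det A_j$.

Models exist: take the relations $p^ky_i-f_i$. Costs lie in $c_1\mathbb Z_{\ge0}$. We may therefore fix a model of least cost and, subject to that, with $s$ least.

**Lemma 3.**

(a) $\sum_jc_js_j\le2dr$.

(b) *Let $g=\sum\lambda_\nu g_\nu$ be a $\mathbb Z_p$-combination of the relations of weight $j$, with some $\lambda_\nu\not\equiv0\pmod{p^E}$. Suppose that $g$ lies in the ideal generated by $p^E$, the relations of weight less than $j$, and homogeneous elements $a_l$ with $0<|a_l|<j$. Then $E\sum_lc_{|a_l|}\ge c_j$.*

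*Proof.* (a) By invertible linear changes of the relations and of the $y_i$, make every $A_j$ diagonal. A unit entry would let us eliminate a variable and a relation without changing the cost or $\pi(P)$. Hence $A_j\equiv0\pmod p$.

Introduce new variables $y_i'=p^{2|y_i|-1}y_i$. Consider a monomial of weight $j$ that is not a single $y_i$. In the new variables its denominator divides $p^{2j-2}$. So multiplying each relation of weight $j$ by $p^{2j-2}$ gives relations in $\mathbb Z_p[x,y']$, with matrices $A_j/p$.

Choose homogeneous $F_i\in P$ with $\pi(F_i)=p^{-k}f_i$. Then $p^{2d}F_i\in\mathbb Z_p[x,y']$. Adjoin variables $z_i$ with relations $p^{2d}z_i-p^{2d}F_i$. The result is a model, and the cost has increased by at most $2dr-\sum c_js_j$. This quantity must be nonnegative.

(b) Write $g\equiv p^Eg_*+\sum a_lb_l$ modulo the lower relations, with all terms of weight $j$. Adjoin variables $z_l$ with relations $p^Ez_l-a_l$, and extend $\pi$ accordingly. Then $g'=g_*+\sum z_lb_l$ is killed by $\pi$. Its row of coefficients in the $y_i$ of weight $j$ is $p^{-E}\lambda A_j$.

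Replace $g_\nu$ by $g'$, where $\operatorname{ord}\lambda_\nu<E$. This multiplies $\det A_j$ by $\lambda_\nu p^{-E}$. We obtain a model whose cost has increased by at most $E\sum c_{|a_l|}-c_j$. ∎

Let $H_b$ be the set of relations with weight in block $b$, and put $G_b=H_0\cup\dots\cup H_b$. By (1) and Lemma 3(a),
$$\#H_b+\dots+\#H_B\le K_b^{d+1}.\tag{3}$$
In particular $s\le K_0^{d+1}$, independently of $n$ and $k$. By Lemma 3(b), the linear forms in $H_0$ are independent modulo $p$.

Our aim is to find a zero of all the relations at which their Jacobian is nondegenerate, uniformly in $k$.

## 3. Frames

Let $X$ run over all the variables of $P$. An *$m$-frame* over a $\mathbb Z_p$-algebra $R$ is a family $\varphi=(\varphi_X)$ of forms $\varphi_X\in R[t_1,\dots,t_m]$ of degree $|X|$. It is a *solution* of a set $G$ of relations if $g(\varphi)=0$ identically for all $g\in G$.

A *direction* is a family $\xi=(\xi_X)$ of forms of degree $|X|-1$. Define the linear map
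$$J_G(\varphi):\ \xi\longmapsto\Big(\sum_X\frac{\partial g}{\partial X}(\varphi)\,\xi_X\Big)_{g\in G}\in\bigoplus_{g\in G}R[t]_{|g|-1}.$$
In monomial bases this is a matrix with at most $\#G\cdot m^{d-1}$ rows. Over a field, $\varphi$ is *free* for $G$ if this map is surjective. Over $\mathbb Z_p$, it is *$e$-free* if the cokernel is killed by $p^e$. The zero frame is a $0$-free solution of $G_0$ for every $m$.

The differential $J'_G(\varphi)$ of the map $\varphi\mapsto G(\varphi)=(g(\varphi))_{g\in G}$ is given by the same formula, one degree higher. This formula commutes with multiplication by each $t_a$. We therefore have the following facts.

**(F1)** Restricting $t$ to a direct summand of $R^m$ preserves solutions, freeness and $e$-freeness. We write $\varphi|_{m'}$ for the restriction to the first $m'$ variables.

**(F2)** If $\varphi$ is $e$-free, then $p^e$ kills the cokernel of $J'_G(\varphi)$, and every frame congruent to $\varphi$ modulo $p^{e+1}$ is $e$-free. If also $G(\varphi)\equiv0\pmod{p^a}$ with $a>2e$, Hensel's lemma gives an $e$-free solution congruent to $\varphi$ modulo $p^{a-e}$.

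**(F3)** Suppose that $\varphi$ is free, and let $I=(t_{m'+1},\dots,t_m)$, where $0\le m'\le m$. Then $J'_G(\varphi)$ maps the frames with entries in $I$ onto $\bigoplus_g I_{|g|}$. Hence restriction from the scheme of solution $m$-frames to that of solution $m'$-frames is smooth at free solutions. Taking $m'=0$ shows that free solutions are smooth points.

Part (b) of the next lemma is a variant of Schanuel's extension of Chevalley's theorem [20].

**Lemma 4.** *Consider at most $K_b^{d+1}$ forms with degrees in $[1,d]$ in $m_b$ variables.*

(a) *Over an algebraically closed field, they vanish on a subspace of dimension $M_b$.*

(b) *Over $\mathbb Z_p$, if $p^a\le K_b$, then their restrictions to some direct summand of rank $M_b$ have all coefficients divisible by $p^a$.*

*Proof.* Put $L=K_b^{d+1}M_b^d$. Since $3d^2+4d+3\le d^3$, there are $M_b$ disjoint groups of $dK_bL$ variables. We choose basis vectors successively, one supported in each group. Each new vector must annihilate at most $L$ forms $F$ with degrees in $[1,d]$. In case (a), a nonzero solution exists by dimension.

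In case (b), the polynomial $\prod_F\binom{F-1}{p^a-1}$ has degree less than the number of variables in the group. So its alternating sum over all $\{0,1\}$-vectors is zero. By Lucas's theorem, its value is a unit exactly when every $F\equiv0\pmod{p^a}$. This holds at the zero vector, and hence at another $\{0,1\}$-vector. Nonzero $\{0,1\}$-vectors with disjoint supports span a direct summand. ∎

## 4. The key consequence of minimality

Fix $1\le b\le B$, and write $K=K_b$, $m=m_b$, $G=G_{b-1}$ and $H=H_b$. Let $\varphi$ be an $m$-frame over $\mathbb Z_p$ that is an $e$-free solution of $G$. Choose integral matrices $C,C'$ with
$$J_G(\varphi)C=p^eI,\qquad J'_G(\varphi)C'=p^eI.$$

Let $u$ be a frame with indeterminate coefficients, and let $\eta$ be a vector of indeterminates. Taylor expansion gives
$$G(\varphi+p^{2e}u+p^eC'\eta)=p^{2e}\big(\eta+J'_G(\varphi)u+\Theta(u,\eta)\big),\tag{4}$$
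where $\Theta$ is integral and all its terms have degree at least $2$. By iteration, there is a unique $\eta(u)$ over $\mathbb Z_p[[u]]$, without constant term, that makes the bracket vanish. Thus
$$\gamma(u)=\varphi+p^{2e}u+p^eC'\eta(u)$$
is a solution of $G$. We have $J_G(\gamma)C=p^eA(u)$, with $A$ integral and $A(0)=I$. Define matrices over $\mathbb Z_p[[u]]$ by
$$\Pi(u)=p^eI-CA^{-1}J_G(\gamma),\qquad \Omega(u)=J_H(\gamma)\,\Pi(u).$$
Then $J_G(\gamma)\Pi=0$. By (3), the number $N$ of rows of $\Omega$ satisfies
$$N\le K^{d+1}m^{d-1}\le K^{d^4-2}.\tag{5}$$

Let $\xi$ be a direction with indeterminate coefficients. By a *product* we mean a product of two elements of $\mathbb Z_p[[u,\xi]]$, neither having a constant term.

**Proposition 5.** *Put $E=2de+(d+2)\delta+1$, and suppose that $E\le K$. Let $\lambda\in\mathbb Z_p^N$ with $\lambda\not\equiv0\pmod{p^{\delta+1}}$. Then, modulo $p^E$ and terms of ordinary degree greater than $d$, the series $\lambda\Omega(u)\xi$ is not a sum of at most $K^{d^7}$ products.*

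*Proof.* Suppose that it is. We shall contradict Lemma 3(b).

*Step 1: polars.* For a relation $g$, expand $g\big((\varphi_X+X)_X\big)=\sum_ig_i$ in $P[t]$. Here $g_i$ has weight $i$ in the variables $X$ and degree $|g|-i$ in $t$. Thus $g_0=g(\varphi)$ and $g_{|g|}=g$. The *polars* of $g$ are the coefficients, with respect to $t$, of the $g_i$ with $0<i<|g|$. There are at most $m^{|g|-i}$ polars of weight $i$.

Let $\mathfrak a\subset P$ be generated by $G$ and all its polars. By (1) and Lemma 3(a), the total price of these polars is at most
$$\sum_{g\in G}c_{|g|}\sum_{a\ge1}\Big(\frac m{K_{b-1}}\Big)^a\le\frac{4drm}{K_{b-1}}.\tag{6}$$

*Step 2: choosing a weight.* View $\lambda$ as a family of linear functionals $\lambda_h$ on $\mathbb Z_p[t]_{|h|-1}$, indexed by $h\in H$. Let $\rho_j\le\infty$ be the least valuation of an entry of a $\lambda_h$ with $|h|=j$. Choose the largest $j$ minimising $\rho_j-j\delta$. Since some $\rho_{j_0}\le\delta$, we have
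$$\rho_j\le d\delta,\qquad \rho_{j'}>\rho_j+\delta\quad(j'>j).\tag{7}$$
By polarisation, the span of the $(j-1)$-th powers of integral linear forms contains $(j-1)!\,\mathbb Z_p[t]_{j-1}$. So there are an integral linear form $\ell_0$ and a relation $h_*$ of weight $j$ with
$$\operatorname{ord}\lambda_{h_*}(\ell_0^{j-1})\le\rho_j+\delta.\tag{8}$$

*Step 3: substitution.* Put $\ell=p^{2e}\ell_0$ and substitute
$$u_X=p^{-2e}X\ell^{|X|},\qquad \xi_X=|X|\,X\,\ell^{|X|-1}.$$
Each coefficient of $u$ or $\xi$ becomes an integral multiple of a variable of $P$. This defines a homomorphism from $\mathbb Z_p[[u,\xi]]$ to the graded ring $\bar P=P/(\mathfrak a+P_{>d})$, in which elements of positive weight are nilpotent. For every relation $g$ we have, in $P[t]$,
$$g(\varphi+p^{2e}u)=\sum_ig_i\ell^i,\qquad J_{\{g\}}(\varphi+p^{2e}u)\,\xi=\sum_{i\ge1}i\,g_i\ell^{i-1}.\tag{9}$$
The second identity is the derivative of the first with respect to $\ell$.

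By the first identity, the entries of $p^{-2e}G(\varphi+p^{2e}u)$ lie in $\mathfrak a$. So over $\bar P$ the bracket in (4) vanishes at $\eta=0$, and the iteration defining $\eta(u)$ gives $0$. By the second identity, $J_G(\gamma)\xi$ maps to $0$. Therefore $\Pi\xi$ and $p^e\xi$ have the same image.

It follows that the component of weight $j$ in the image of $\lambda\Omega\xi$ is
$$j\,p^{e(2j-1)}\sum_{h\in H,\ |h|\ge j}\lambda_h\big(h_j\,\ell_0^{j-1}\big).$$
Put $E'=\operatorname{ord}(j)+e(2j-1)+\rho_j+\delta+1$, so that $E'\le E$. By (7), the terms with $|h|>j$ vanish modulo $p^{E'}$. The remaining sum is
$$g^*=j\,p^{e(2j-1)}\sum_{|h|=j}\lambda_h(\ell_0^{j-1})\,h.$$
By (8), the coefficient of $h_*$ in it is nonzero modulo $p^{E'}$.

*Step 4: halving the degree.* The component of weight $j$ in the image of a product has the form $\sum_{0<i<j}a_ib_{j-i}$, where subscripts denote weights. Each summand has a factor of weight at most $j/2\le2^{b-1}$.

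Hence $g^*$ lies in the ideal generated by $p^{E'}$, $\mathfrak a$, and at most $dK^{d^7}$ homogeneous elements with weights in $[1,2^{b-1}]$. Lemma 3(b), together with (1) and (6), gives
$$K^{-d}\le c_j\le K\cdot\frac{dK^{d^7}+4drm}{K^{d^8}}\le 2K^{d^7+2-d^8}.$$
This is false. ∎

## 5. Small primes

The next lemma says that bias implies low rank over $\mathbb Z/p^E$. For finite fields, see [12, 19]. The proof uses field extensions as in [19], and monotonicity of bias as in [18].

**Lemma 6.** *Let $1\le i<d$, and let $D\ge2^d$ be an integer. Let $\Phi(z_1,\dots,z_i,w)$ be a multilinear form on finite free $\mathbb Z_p$-modules. Suppose that*
$$\beta:=\Pr_{z_1,\dots,z_i}\big[\Phi(z_1,\dots,z_i,\cdot)\equiv0\bmod p^E\big]\ge2^{-D}.$$
*Then, modulo $p^E$, $\Phi$ is a sum of at most $D^{d^2+1}$ products of two multilinear forms in complementary nonempty sets of slots.*

*Proof.* Let $O$ be the ring of integers of the unramified extension of $\mathbb Q_p$ of degree $D$. Let $\beta_O$ be the corresponding probability over $O$. Expand each $z_a$ in a basis of $O$, and require the congruence for all $D^i$ tuples of components. Applying Hölder's inequality $i$ times gives
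$$\beta_O\ge\beta^{D^i}\ge2^{-D^d}.\tag{10}$$

Also, $\beta_O$ is the mean of $\chi(\Phi)$, where $\chi$ is an additive character of $O/p^E$ that is nontrivial on $p^{E-1}O$. The mean over any one slot is the indicator that a linear form vanishes modulo $p^E$. Hence composing the slots with linear maps cannot decrease $\beta_O$.

Put $L=D^{d+1}$, and take vectors of indeterminates $v_{a,l}$ for $a\le i$ and $l\le L$. Form the matrix with the $L^i$ rows
$$\Phi_{\mathbf l}=\Phi(v_{1,l_1},\dots,v_{i,l_i},\cdot).$$
Let $\mu_q\le\infty$ be the least valuation of a coefficient of a $q\times q$ minor, with $\mu_0=0$. Every minor has degree at most $iL^i\le D^{d^2}<p^D$. So each nonzero minor, divided by its content, takes a unit value at some point over $O$.

Suppose that $\mu_q<\mu_{q-1}+E$ for all $1\le q\le L^i$. Specialise the $v_{a,l}$ over $O$ so that a maximal minor has valuation $\mu_{L^i}$. The minors of the next size down still have valuation at least $\mu_{L^i-1}$. By Smith normal form, $p^{E-1}$ kills the cokernel.

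So there are vectors $w_l$ such that $\Phi_{\mathbf l}(w_l)$ equals $p^{E-1}$ if $l_1=\dots=l_i=l$, and $0$ otherwise. Restricting to this diagonal form gives $\beta_O\le(i/p^D)^L\le2^{-L}$, contradicting (10).

Thus for some $q\le L^i$ we have $\mu_{q-1}<\infty$ and $\mu_q\ge\mu_{q-1}+E$. Border a minor attaining $\mu_{q-1}$ by one fixed further row and an arbitrary column. Expanding along that column and dividing by $p^{\mu_{q-1}}$ gives
$$\sum_{\mathbf l}R_{\mathbf l}(v)\,\Phi_{\mathbf l}(w)\equiv0\pmod{p^E},$$
with integral polynomials $R_{\mathbf l}$. Some $R_{\mathbf l^*}$ takes a unit value at a point $v^0$ over $O$.

Start from $v^0$, add $z_a$ to $v_{a,l_a^*}$ for each $a$, and extract the part multilinear in $z_1,\dots,z_i$. One term is $R_{\mathbf l^*}(v^0)\Phi(z_1,\dots,z_i,w)$. The others are at most $2^iL^i$ products of the required kind, over $O$.

Divide by the unit and apply a $\mathbb Z_p$-linear retraction $O\to\mathbb Z_p$. Each product becomes a sum of at most $D$ products, and $D\,2^iL^i\le D^{d^2+1}$. ∎

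Put $e_b=d^{3b+1}$.

**Proposition 7.** *Suppose that $Q\ge p^{2e_B+1}$. Then, for $0\le b\le B$, the system $G_b$ has an $e_b$-free solution $M_b$-frame over $\mathbb Z_p$.*

*Proof.* For $b=0$, take the zero frame. For $b\ge1$, restrict the previous frame to $m_b$ variables, and use §4 with $e=e_{b-1}$. Since $\delta\le e$, we have $E\le4de$. Thus $e+dE\le e_b$ and $E\le p^{dE}\le K$.

We claim that $p^{dE}$ kills the cokernel of $\Omega(p^Ez)$ for some integral $z$. Suppose not. Then for each $z$ there is a primitive $\lambda$ with
$$\lambda\Omega(p^Ez)\equiv0\pmod{p^{dE}}.$$
There are at most $K^N$ choices of $\lambda$ modulo $p^{dE}$. So a single $\lambda$ works for a set $Z$ of residues $z$ modulo $p^{dE}$ of density at least $K^{-N}$.

Write $\lambda\Omega(u)=\sum_iW_i(u)$, with $W_i$ homogeneous of ordinary degree $i$. For $z\in Z$ and $0\le i<d$,
$$\sum_{a\le i}p^{Ea}W_a(z)\equiv0\pmod{p^{E(i+1)}}.\tag{11}$$
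In particular $W_0\equiv0\pmod{p^E}$.

For $1\le i<d$, let $\Phi_i(z_1,\dots,z_i,\xi)$ be the $i$-fold difference of $W_i(\cdot)\xi$. It is multilinear, and $\Phi_i(u,\dots,u,\xi)=i!\,W_i(u)\xi$. By Cauchy–Schwarz and (5), all $2^i$ points $z+\sum_{a\in S}z_a$, for $S\subseteq\{1,\dots,i\}$, lie in $Z$ with probability at least
$$K^{-2^iN}\ge2^{-K^2N}\ge2^{-K^{d^4}}.$$
When they do, differencing (11) gives $\Phi_i(z_1,\dots,z_i,\cdot)\equiv0\pmod{p^E}$.

Apply Lemma 6 with $D=K^{d^4}$. Modulo $p^E$ and terms of degree greater than $d$, it expresses $(d-1)!\,\lambda\Omega(u)\xi$ as a sum of at most $dD^{d^2+1}\le K^{d^7}$ products. This contradicts Proposition 5 for the vector $(d-1)!\,\lambda$, and proves the claim.

For such a $z$, all our series converge at $u=p^Ez$. The frame $\psi=\gamma(p^Ez)$ is an $e$-free solution of $G$. Since $J_G(\psi)\Pi=0$, the image of $\ker J_G(\psi)$ under $J_H(\psi)$ contains $p^{dE}\mathbb Z_p^N$. Hence $\psi$ is $(e+dE)$-free, and so $e_b$-free, for $G_b$.

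By (3) and Lemma 4(b), some restriction of $\psi$ to a direct summand of rank $M_b$ solves $H$ modulo $p^{2e_b+1}$. Now apply (F1) and (F2). ∎

## 6. Large primes

In this section assume that $p>K_0^{3d}$, so that $\delta=0$. Let $\mathbb F=\overline{\mathbb F}_p$, and let $Y_b^m$ be the $\mathbb F_p$-scheme of solution $m$-frames of $G_b$.

Give the coefficients of $\varphi_X$ weight $|X|$. For $m\le K_0$, every minor of $J_{G_b}$ is then homogeneous, of weight at most $dK_0^{2d}<p/2$.

A *chain of length $b$* is an $M_0$-frame $\varphi$ over $\mathbb F$ such that $\varphi|_{M_i}$ is a free solution of $G_i$ for each $0\le i\le b$. For $m\le M_b$, the restrictions of such chains form an open subset of $Y_b^m(\mathbb F)$. This follows by induction on $b$ from (F3), since freeness is an open condition and smooth maps are open.

The next proof combines Chevalley's polynomial with the Frobenius splitting arguments of Fedder [9] and Hochster–Huneke [11].

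**Lemma 8.** *Suppose that a chain of length $b$ exists, and let $1\le m\le K_b$. Then $Y=Y_b^m$ is geometrically integral. Moreover, every homogeneous polynomial $\Delta$ over $\mathbb F_p$ of weight less than $p$ that is nonzero on $Y$ is nonzero at some point of $Y(\mathbb F_p)$.*

*Proof.* Let $u_1,u_2,\dots$ be the coordinates on $m$-frames. Write $g(u)=\sum_\alpha g^{(\alpha)}(u)t^\alpha$, so that the $g^{(\alpha)}$ with $g\in G_b$ define $Y$. Let $\Gamma$ be their product.

*Step 1.* Suppose that $\Delta$ is homogeneous of weight less than $p$, and that $\Delta(\varphi|_m)\ne0$ for some chain $\varphi$. We show that
$$\Delta\,\Gamma^{p-1}\notin(u_1^p,u_2^p,\dots).\tag{12}$$

Let $Z_i$ consist of a symbol $0$ and all triples $(g,\alpha,\nu)$ with $g\in H_i\cup\dots\cup H_b$, with $t^\alpha$ a monomial of degree $|g|$ in $t_1,\dots,t_m$, and with $1\le\nu\le|g|$. By (3), $m\,\#Z_i\le M_i$.

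We can therefore label some of the $M_0$ variables of $\varphi$ as $t_{a,l}$, for $a\le m$ and $l\in Z_0$, so that those with $l\in Z_i$ lie among the first $M_i$. We take the $t_{a,0}$ to be the first $m$. Writing $t^\alpha=\prod_\nu t_{a(\alpha,\nu)}$, put
$$F_g=\sum_\alpha\prod_{\nu=1}^{|g|}t_{a(\alpha,\nu),\,(g,\alpha,\nu)}.$$

There is a frame $\varphi^\tau\equiv\varphi\pmod\tau$ over $\mathbb F[[\tau]]$ such that
$$g(\varphi^\tau)|_{M_i}=\tau F_g|_{M_i}\qquad(0\le i\le b,\ g\in G_i).$$
Indeed, construct $\varphi^\tau|_{M_i}$ for $i=b,b-1,\dots,0$ in turn. At each stage, (F3) and Hensel's lemma solve the new equations using only the new coefficients.

Now substitute $t_{a,l}=t_az_l$, and set the unlabelled variables to zero. We obtain an $m$-frame $\psi$ over $\mathbb F((\tau))[z]$ whose coordinates have no constant term in $z$. For $g\in H_i$ it satisfies
$$g^{(\alpha)}(\psi)\equiv\tau\prod_\nu z_{(g,\alpha,\nu)}\pmod{(z_l:\ l\notin Z_i)}.$$

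Work modulo all the $z_l^p$, and multiply the factors of $\Gamma(\psi)^{p-1}$ in the order $H_0,H_1,\dots$. Each block contributes the $(p-1)$-th powers of its own variables. These variables may then be set to zero in all later factors. Thus $(\Delta\Gamma^{p-1})(\psi)$ is congruent to a power of $\tau$ times
$$\Delta(\varphi^\tau|_m)\,z_0^{|\Delta|}\prod_{l\ne0}z_l^{p-1},$$
which is nonzero. Evaluation at $\psi$ sends every $u_i^p$ into the ideal generated by the $z_l^p$, so (12) follows.

*Step 2: integrality.* Let $S$ be the coordinate ring of $Y$ over $\mathbb F$. Let $\Delta_0$ be a maximal minor of $J_{G_b}$ that is nonzero at the restriction of some chain. By (F3), $S[1/\Delta_0]$ is regular.

By (12), some monomial $u^{\omega_0}$ with all exponents less than $p$ occurs in $\Delta_0\Gamma^{p-1}$. Every polynomial can be written uniquely as $\sum_\omega a_\omega^pu^\omega$, with all exponents in $\omega$ less than $p$. Let $\theta_0$ send it to $a_{\omega_0}$, and put $\theta(a)=\theta_0(a\Gamma^{p-1})$.

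The map $\theta$ is additive and satisfies $\theta(a^pa')=a\theta(a')$. It preserves the ideal of $Y$, because $(g^{(\alpha)})^p$ divides $g^{(\alpha)}\Gamma^{p-1}$. So it acts on $S$ and on $S[1/\Delta_0]$. By homogeneity, $\theta(\Delta_0)$ is a nonzero constant. After rescaling $\theta$,
$$\theta(\Delta_0a^p)=a.$$

This identity shows that $\Delta_0$ is a nonzerodivisor in $S$. It also shows that $a\in S[1/\Delta_0]$ lies in $S$ whenever $a^p$ does.

Let $\epsilon$ be an idempotent of $S[1/\Delta_0]$. Then $(\Delta_0\epsilon)^{p^q}\in S$ for large $q$. Hence $\Delta_0\epsilon\in S$, and so $\epsilon=\theta(\Delta_0\epsilon)\in S$. The ring $S$ is positively graded over $\mathbb F$, so $\epsilon$ is $0$ or $1$. The regular ring $S[1/\Delta_0]$ is therefore a domain, and so is its subring $S$.

*Step 3: rational points.* The restrictions of chains are now dense in $Y$. So (12) holds for every $\Delta$ in the statement. The part of highest weight in
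$$\Delta\prod_{g,\alpha}\big(1-(g^{(\alpha)})^{p-1}\big)$$
thus contains a monomial with all exponents less than $p$. The reductions $u_i^p\mapsto u_i$ lower the weight, so they cannot cancel this monomial. The displayed polynomial is therefore nonzero at some $\mathbb F_p$-point. That point lies on $Y$ and has $\Delta\ne0$. ∎

**Proposition 9.** *If $p>K_0^{3d}$, then $G_B$ has a $0$-free solution $1$-frame over $\mathbb Z_p$.*

*Proof.* We construct chains by induction. The zero frame is a chain of length $0$. Given a chain of length $b-1$, put $Y=Y_{b-1}^{m_b}$, which is geometrically integral by Lemma 8.

Apply Lemma 8 to a product of two minors. This gives a point of $Y(\mathbb F_p)$ that is free for $G=G_{b-1}$ and at which $J_{G_b}$ has its generic rank on $Y$. Lift it by (F2) to a $0$-free solution of $G$ over $\mathbb Z_p$. Use §4 with $e=0$ and $E=1$, and reduce modulo $p$.

Here $\Pi$ is a projector onto $\ker J_G(\gamma)$. So
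$$\operatorname{rank}J_{G_b}(\gamma)=\operatorname{rank}J_G(\gamma)+\operatorname{rank}\Omega,$$
both at $u=0$ and over the fraction field of $\mathbb F_p[[u]]$. In both cases $J_G(\gamma)$ is surjective. Since $\gamma(u)$ is a point of $Y$, it follows that $\Omega(u)$ and $\Omega(0)$ have the same rank.

Suppose that this rank is less than $N$. Cramer's rule then gives a row vector $R(u)$ over $\mathbb F_p[[u]]$ with $R\Omega=0$ and $R(0)\ne0$. Hence
$$R(0)\Omega(u)\xi=-\sum_{l=1}^N\big(R_l(u)-R_l(0)\big)\,(\Omega(u)\xi)_l.$$
This is a sum of $N$ products, contradicting Proposition 5.

So a general point of $Y$ is free for $G_b$. Choose one that is also the restriction of a chain of length $b-1$. By Lemma 4(a), after a linear change of the first $m_b$ variables, its restriction to the first $M_b$ variables solves $H_b$. By (F1), we have a chain of length $b$.

Finally, apply Lemma 8 with $b=B$, $m=1$ and $\Delta=\Delta_0$. This gives a free solution over $\mathbb F_p$, which lifts by (F2). ∎

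## 7. Proofs of the main results

*Proof of Theorem 1.* Put $p_0=(2r)^{3d^{8B+2}}$.

- If $p>p_0$, take $Q=(2r)^d$. Then $K_0^{3d}=p_0$, and Proposition 9 applies.
- If $p\le p_0$, take $Q=p_0^{d^{3B+2}}$. Then $Q\ge p^{2e_B+1}$, and Proposition 7 applies.

In both cases, (3) gives
$$s\le K_0^{d+1}\le(2r)^{3(d+1)d^{19B+4}}\le(2r)^{d^{21B}}=(2r)^{2^{21B^2}}.$$
Suppose that $n$ exceeds this bound, and put $e=e_B$.

In both cases we have an $e$-free solution $1$-frame of all the relations. This is a zero $z\in\mathbb Z_p^{n+s}$ at which $p^e$ kills the cokernel of the Jacobian. As $n>s$, the kernel of the Jacobian contains a primitive vector $w\in\mathbb Z_p^n\times\{0\}$.

The point $z+p^{e+1}w$ is $e$-free and solves the relations modulo $p^{2e+2}$. By (F2), it is congruent modulo $p^{e+2}$ to an exact zero $z'$. The $x$-parts of $z$ and $z'$ differ modulo $p^{e+2}$. By (2), one of them is a vector $x\in\mathbb Z_p^n$ with
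$$x\not\equiv0\pmod{p^{e+2}},\qquad f_1(x)\equiv\dots\equiv f_r(x)\equiv0\pmod{p^k}.$$
Here $k$ is arbitrary, and $e$ does not depend on $k$. By compactness, the $f_i$ have a common nonzero zero. ∎

*Proof of Corollary 2.* Let $d$ again denote $\deg V$. We may assume that $d\ge2$.

We use the passage to a complete intersection in [7, §1] and [23, §2], which rests on [3]. Since $\dim V>d(2d-3)$, the variety $V$ is cut out in its linear span by rational forms whose degrees are at least $2$ and have product $d$. There are at most $B$ of these forms. Since $2^{2^{22B^2}}\ge(2B)^{2^{21B^2}}$, Theorem 1 gives $V(\mathbb Q_p)\ne\emptyset$ for every $p$.

By [7, Theorem 1.1], a smooth, geometrically integral projective variety over $\mathbb Q$ of degree $d$ and dimension at least $(d-1)2^d-1$ satisfies the Hasse principle. This applies to $V$. ∎
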